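\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\com}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\renewcommand{\O}{\Omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\i}{\mathrm i}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title[The maximal ergodic theorem for contractions]{The maximal ergodic theorem for all contractions on $L_p$, $p\neq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
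Let $1<p<\infty$ and $p\ne2$. We prove that every linear contraction $T$ on $L_p(\O)$ satisfies
$$\Big\|\sup_{n\ge1}\Big|\frac1n\sum_{k=0}^{n-1}T^kf\Big|\,\Big\|_p\le C_p\|f\|_p,\qquad f\in L_p(\O).$$
Consequently, its ergodic averages converge almost everywhere. The same holds for every strongly continuous contraction semigroup. No positivity or regularity is assumed, and the operators need not act on any other $L_q$. This answers the question left by Akcoglu's theorem for positive contractions and Burkholder's counterexample on $L_2$. We also determine how the inequality degenerates at $p=2$: the best constant is of the exact order $\log\log\frac1{|p-2|}$.

The proof uses neither dilation nor transference. We attach an energy to the semigroup and show that smooth cut-offs operate on it when $p\ne2$. This allows us to run Doob's argument without a filtration.
\end{abstract}

\maketitle

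\section{Introduction}

This article belongs to the effort, begun in Stein's monograph \cite{St}, to find out how much of harmonic analysis survives for a general semigroup of operators. Stein proved a square function inequality and a maximal inequality for symmetric diffusion semigroups. His hypotheses were weakened by Cowling \cite{Co} and by Le Merdy and Xu \cite{LMX}. Xu \cite{Xu} then developed the vector-valued Littlewood-Paley-Stein theory for semigroups of \emph{regular} contractions on $L_p$, for a single $p$. The maximal inequalities in these works come from ergodic theory, and the ergodic theorems available so far require regularity. Our subject is whether this requirement can be dropped.

We start with the classical result. Let $(\O,\mathcal A,\mu)$ be a $\sigma$-finite measure space and $1<p<\infty$. For a contraction $T$ and a strongly continuous contraction semigroup $\{T_t\}_{t>0}$ on $L_p(\O)$, put
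$$M_n^T=\frac1n\sum_{k=0}^{n-1}T^k,\qquad M_t=\frac1t\int_0^tT_s\,ds.$$
A contraction $T$ is called regular if $|Tf|\le S|f|$ for some positive contraction $S$ and all $f$.

\medskip\noindent{\bf Theorem A} (Akcoglu \cite{Ak}). \emph{If $T$ is a regular contraction on $L_p(\O)$, then $\|\sup_n|M^T_nf|\|_p\le p'\|f\|_p$, and $M^T_nf$ converges almost everywhere for every $f\in L_p(\O)$.}

\medskip
This covers the Dunford-Schwartz operators, the invertible isometries for $p\neq2$ (Ionescu Tulcea \cite{IT}) and the Lamperti contractions (Kan \cite{Ka}). Some hypothesis is needed on $L_2$, where Burkholder \cite{Bu} found a contraction whose averages diverge. On $L_1$ even positivity does not suffice \cite{Ch}, and on $L_p$ power boundedness does not suffice \cite{Fe}. For general contractions on $L_p$ with $p\ne2$ the question has, to our knowledge, remained open; see \cite[Chapter~5]{Kr} and \cite[Chapter~11]{EFHN}. Akcoglu's method cannot reach it, since for $p\ne2$ a contraction that dilates to an isometry of an $L_p$-space is necessarily regular \cite{Pe}.

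The purpose of the article is to settle this question. Set
$$\Lambda=\log\Big(e+\frac1{|p-2|}\Big).$$
We write $a\les b$ if $a\le c_p\,b$, where $c_p$ depends only on $p$ and stays bounded on compact subsets of $(1,\infty)$, \emph{including those containing} $2$. We write $a\approx b$ if $a\les b\les a$. Here are the principal results.

\begin{thm}\label{main}
Let $1<p<\infty$, $p\ne2$, and let $\{T_t\}_{t>0}$ be a strongly continuous semigroup of contractions on $L_p(\O)$. Then
$$\big\|\sup_{t>0}|M_tf|\,\big\|_p\les\log(1+\Lambda)\,\|f\|_p,\qquad f\in L_p(\O).$$
\end{thm}

As usual, we choose a version of $M_tf$ that is continuous in $t>0$ at almost every point.

\begin{thm}\label{discrete}
Let $1<p<\infty$, $p\ne2$, and let $T$ be a contraction on $L_p(\O)$. Then
$$\big\|\sup_{n\ge1}|M^T_nf|\,\big\|_p\les\log(1+\Lambda)\,\|f\|_p,\qquad f\in L_p(\O).$$
\end{thm}

\begin{cor}\label{pointwise}
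In the setting of these theorems, let $f\in L_p(\O)$. Then $M_n^Tf$ converges almost everywhere as $n\to\infty$, $M_tf$ converges almost everywhere as $t\to\infty$, and $M_tf\to f$ almost everywhere as $t\to0$.
\end{cor}

Thus, among the exponents $1\le p<\infty$, the pointwise ergodic theorem holds for all contractions on $L_p$ exactly when $p\notin\{1,2\}$. We also obtain a maximal inequality of Stein-Cowling type with no symmetry, positivity or regularity. Let $\Sigma_\gamma=\{z\ne0:|\arg z|<\gamma\}$.

\begin{cor}\label{stein}
Let $1<p<\infty$, $p\ne2$. Assume that $\{T_t\}_{t>0}$ is strongly continuous on $L_p(\O)$ and extends analytically to contractions $T_z$, $z\in\Sigma_{\gamma_0}$, where $0<\gamma_0\le\frac\pi2$. Then for $0<\gamma<\gamma_0$
$$\big\|\sup_{z\in\Sigma_\gamma}|T_zf|\,\big\|_p\le C_{p,\gamma,\gamma_0}\|f\|_p,\qquad f\in L_p(\O).$$
\end{cor}

The very slow growth of our constants near $p=2$ is the true one. Let $\mathsf C_p$ and $\mathsf C_p^{\mathrm d}$ be the best constants in Theorems~\ref{main} and~\ref{discrete}, taken over all complex $L_p$-spaces and all semigroups, respectively all contractions.

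\begin{thm}\label{optimal}
For $0<|p-2|\le\frac1{100}$ we have $\displaystyle\mathsf C_p\approx\mathsf C_p^{\mathrm d}\approx\log\log\frac1{|p-2|}$.
\end{thm}

\begin{problem}
(i) Do the $r$-variation inequalities, $r>2$, hold for the averages of all contractions on $L_p$, $p\neq2$? (ii) Does Corollary~\ref{stein} remain true if the analytic extension of the contraction semigroup is merely bounded?
\end{problem}

We now describe the method and the contents. By And\^o's theorem \cite{An}, contractive projections on $L_p$ are weighted conditional expectations when $p\ne2$. One may therefore hope that the almost invariant vectors of a semigroup behave like functions measurable with respect to a filtration. To make this quantitative, we measure invariance by the energy
$$\E(U)=\Re\la A^\beta U,\,|U|^{p-2}U\ra,$$
where $-A$ is the generator, $\beta$ is small and $U$ takes values in a Hilbert space. The energy is exactly preserved by the duality map $U\mapsto|U|^{p-2}U$. Section~\ref{energy} shows that it is also equivalent to a convex functional of Besov type, and so is stable under linear operations. For $p\ne2$ these two operations generate a smooth functional calculus. This is proved in section~\ref{calculus}, and it is the only place where $p\ne2$ is essential. The calculus yields a running maximum of controlled energy, which takes the place of stopping times in the proof of Theorem~\ref{main} in section~\ref{proofmain}. Section~\ref{consequences} deduces Theorem~\ref{discrete} and the corollaries, and section~\ref{optimality} proves the optimality.

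Throughout, $p'$ is the conjugate index of $p$. Scalars are complex; the real case follows by complexification, which preserves operator norms on $L_p$.

\section{The energy}\label{energy}

This section and the next are preparatory. Until the end of section~\ref{proofmain} we assume that $p\neq2$ and that, for some $\e>0$,
\begin{equation}\label{bounded}
T_t=e^{-tA}\ \text{ with $A$ bounded},\qquad\|T_t\|\le e^{-\e t}.
\end{equation}
This is harmless. The semigroups generated by $-\e-A(1+\e A)^{-1}$ satisfy \eqref{bounded} and converge strongly to $T_t$, locally uniformly in $t$. A maximal inequality over finitely many $t$ passes to this limit, and none of our constants depends on $\e$ or $\|A\|$.

Under \eqref{bounded} all orbits have versions continuous in time, and Bochner integrals may be computed pointwise. Moreover, the maximal function
$$w=\sup_{t>0}|M_tf|$$
satisfies $|f|\le w\le|f|+\int_0^\infty|AT_sf|\,ds$, so $w\in L_p(\O)$.

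The letter $H$ will denote a finite dimensional Hilbert space, with norm $|\cdot|$. By the Marcinkiewicz-Zygmund theorem, a contraction on $L_p(\O)$ extends to a contraction on $L_p(\O;H)$; we keep the same notation for the extension. Adjoints refer to the sesquilinear pairing $\la\cdot,\cdot\ra$ between $L_p(\O;H)$ and $L_{p'}(\O;H)$. We put
$$Jx=|x|^{p-2}x,\qquad J'x=|x|^{p'-2}x,$$
so that $J'=J^{-1}$.

\subsection{Elementary inequalities}
For $a,x\ge0$ let
$$\f_p(a,x)=(a+x)^{p-2}x^2,\qquad\f_p(a,0)=0.$$
This function is convex and increasing in $x$, and $\f_p(a,x)/x$ is increasing in $x$. In the variable $a$ it is increasing if $p>2$ and decreasing if $p<2$. It changes by a bounded factor when $a$ is replaced by $a'\approx a$. Moreover,
\begin{equation}\label{scale}
\f_p(a,\lambda x)\le\max(\lambda^2,\lambda^p)\,\f_p(a,x),\qquad\lambda\ge0.
\end{equation}
For $x,y>0$, either $y\le\f_p(a,x)/x$ or $x\les\f_{p'}(a^{p-1},y)/y$. Together with \eqref{scale}, this gives Young's inequality: for every $\delta>0$,
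\begin{equation}\label{young}
xy\le\delta\,\f_p(a,x)+C_\delta\,\f_{p'}(a^{p-1},y),
\end{equation}
and the same with $\delta$ and $C_\delta$ exchanged. Here $C_\delta\les1$ whenever $\delta\approx1$. Finally, for $x,h\in H$ not both zero we have the standard estimate
\begin{equation}\label{segment}
\int_0^1(1-s)|x+sh|^{p-2}ds\approx\int_0^1|x+sh|^{p-2}ds\approx(|x|+|h|)^{p-2}.
\end{equation}
The Hessian of $|x|^p$ is comparable to $|x|^{p-2}$ times the identity, so Taylor's formula yields
\begin{equation}\label{taylor}
|y|^p-|x|^p-p\Re(y-x,Jx)_H\approx\f_p(|x|,|y-x|)\approx\f_p(|y|,|y-x|).
\end{equation}
These facts are familiar from the study of the $p$-Laplacian; see \cite{DE}.

\subsection{Subordination}
Let $\beta$ be the largest number of the form $2^{-m}$ such that $\beta\le\frac14$ and $\beta p'\le\frac12$. Let $\pi_t=\pi_t^\beta$ be the probability measure on $(0,\infty)$ with Laplace transform $e^{-tz^\beta}$, and let
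$$d\nu(s)=d\nu^\beta(s)=\frac{\beta}{\Gamma(1-\beta)}\,\frac{ds}{s^{1+\beta}}.$$
We will use
$$B=A^\beta=\int_0^\infty(I-T_s)\,d\nu(s),\qquad P_t=e^{-tB}=\int_0^\infty T_s\,d\pi_t(s).$$
The operator $B$ is bounded and each $P_t$ is a contraction. We claim that
\begin{equation}\label{sub}
\pi_t\le t\,\nu\qquad\text{and}\qquad|P_tf|\les w.
\end{equation}
For the exponent $\frac12$ we have $d\pi_t^{1/2}(s)=te^{-t^2/4s}d\nu^{1/2}(s)$, which gives the first inequality. It persists when the exponent $b$ is halved, because
$$\pi^{b/2}_t=\int\pi^b_r\,d\pi^{1/2}_t(r)\le t\int\pi^b_r\,d\nu^{1/2}(r)=t\,\nu^{b/2}.$$
The last identity is checked by integrating $1-e^{-sz}$ against both measures.

For the second inequality, let $k_t$ be the density of $\pi^{1/2}_t$. Then $e^{-t\sqrt A}=-\int sk_t'(s)M_s\,ds$, and $\int s|k_t'(s)|\,ds$ is an absolute constant. It remains to note that $P_t$ is an average of the operators $e^{-r\sqrt A}$.

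\subsection{The energy and its convex form}
For $U\in L_p(\O;H)$ and a measurable function $a\ge0$ on $\O$, define
$$\E(U)=\Re\la BU,JU\ra,\qquad\N(U;a)=\int_0^\infty\!\!\int_\O\f_p\big(a,|U-T_sU|\big)\,d\mu\,d\nu(s).$$
Let $\E^*$ and $\N^*$ be the same quantities for the semigroup $\{T_t^*\}_{t>0}$ on $L_{p'}(\O;H)$, with the same $\beta$. Then
\begin{equation}\label{selfdual}
\E^*(JU)=\E(U).
\end{equation}
The functional $\N(\cdot\,;a)$ is convex. If $R$ is a constant linear map between Hilbert spaces with $\|R\|\les1$, then $\N(RU;a)\les\N(U;a)$. The dependence on the weight $a$ is that of $\f_p$. We will use these properties freely. Jensen's inequality and \eqref{sub} also give
\begin{equation}\label{jensen}
\int_\O\f_p\big(a,|U-P_\tau U|\big)\,d\mu\le\tau\,\N(U;a),
\end{equation}
and likewise for the adjoint semigroup.

\begin{lem}\label{bilinear}
For $U\in L_p(\O;H)$, $W\in L_{p'}(\O;H)$, any weight $a$ and any $\delta>0$,
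$$\int_0^\infty\big|\la U-T_sU,W\ra\big|\,d\nu(s)\le C_\delta\,\N(U;a)+\delta\,\N^*(W;a^{p-1}).$$
\end{lem}

\begin{proof}
The left hand side, call it $Q$, is finite by \eqref{bounded}. We use the identity
$$2(I-T_s)=(I-T_s)^2+(I-T_{2s})$$
and the homogeneity of $\nu$ to get
$$2Q\le\int_0^\infty\!\!\int_\O|U-T_sU|\,|W-T_s^*W|\,d\mu\,d\nu(s)+2^\beta Q.$$
Since $2^\beta\le2^{1/4}$, the assertion follows from \eqref{young}.
\end{proof}

The next proposition is the basis of everything that follows.

\begin{prop}\label{equiv}
For $U\in L_p(\O;H)$ we have
$$\E(U)\approx\N(U;|U|)\approx\N^*(JU;|U|^{p-1}).$$
\end{prop}

\begin{proof}
Apply \eqref{taylor} with $x=U$ and $y=T_sU$, and integrate over $\O$. As $\|T_sU\|_p\le\|U\|_p$, we obtain
$$\int_\O\f_p\big(|U|,|U-T_sU|\big)\,d\mu\les\Re\la U-T_sU,JU\ra.$$
Integration in $s$ gives $\N(U;|U|)\les\E(U)$. The same argument for the adjoint semigroup, combined with \eqref{selfdual}, gives $\N^*(JU;|U|^{p-1})\les\E(U)$. Now Lemma~\ref{bilinear}, with $\delta$ small, shows that
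$$\E(U)\le C_\delta\,\N(U;|U|)+\tfrac12\,\E(U).$$
As $\E(U)$ is finite, $\E(U)\les\N(U;|U|)$. The remaining inequality is this one for the adjoint semigroup.
\end{proof}

Let $u_t=P_tf$. Since $\frac d{dt}\|u_t\|_p^p=-p\,\E(u_t)$, we have
\begin{equation}\label{total}
\int_0^\infty\E(u_t)\,dt\le\|f\|_p^p.
\end{equation}
The following lemma replaces the orthogonality of martingale differences.

\begin{lem}\label{increment}
For $0<t\le t'$,
$$\int_\O\f_p\big(|u_{t'}|,|u_t-u_{t'}|\big)\,d\mu\les\|u_t\|_p^p-\|u_{t'}\|_p^p+t'\E(u_{t'}).$$
\end{lem}

\begin{proof}
Put $x=u_t$, $\tau=t'-t$ and $y=P_\tau x$, and let $D$ be the left hand side. By \eqref{taylor},
$$D\les\|x\|_p^p-\|y\|_p^p-p\Re\la x-y,Jy\ra.$$
Write
$$\la x-y,Jy\ra=\la x-y,(I-P_\tau^*)Jy\ra+\la y-P_\tau y,Jy\ra.$$
The last term has nonnegative real part, because $P_\tau$ is a contraction. By \eqref{young}, \eqref{jensen} and Proposition~\ref{equiv}, the modulus of the other term is at most $\delta D+C_\delta\,\tau\,\E(y)$. A small $\delta$ gives the result.
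\end{proof}

\section{A smooth functional calculus}\label{calculus}

The results of this section apply equally to $\{T_t\}$ on $L_p$ and to $\{T_t^*\}$ on $L_{p'}$; note that $|p'-2|\approx|p-2|$. The letter $K$ denotes a constant $K\ge1$ with $\log K\les\Lambda^2$, which may change from line to line.

We begin with a product rule. It fails for $p=2$.

\begin{lem}\label{product}
There is a constant $K_0\ge1$ with $\log K_0\les\Lambda$ such that
$$\E(\xi\zeta X)\le K_0\big(\E(X)+\E(\xi X)+\E(\zeta X)\big)$$
for all $X\in L_p(\O;H)$ and all measurable $\xi,\zeta:\O\to\mathbb T$, where $\mathbb T$ is the unit circle.
\end{lem}

\begin{proof}
Let $E$ be the sum in parentheses. For $0<\delta\le\frac14$ and $z=(z_1,z_2)\in\mathbb T^2$, put
$$X_z=(1+\delta z_1\xi+\delta z_2\zeta)X.$$
Then $|X_z|\approx|X|$. By Proposition~\ref{equiv} and convexity, $\E(X_z)\approx\N(X_z;|X|)\les E$. A second use of that proposition gives
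$$\N^*(JX_z;|X|^{p-1})\les E.$$
We have $JX_z=G(\delta z_1\xi+\delta z_2\zeta)\,JX$ with $G(y)=(1+y)^{p/2}(1+\bar y)^{p/2-1}$. By the invariance of Haar measure,
$$\int_{\mathbb T^2}\bar z_1\bar z_2\,JX_z\,dz=\kappa\,J(\xi\zeta X),\qquad\kappa=\int_{\mathbb T^2}\bar z_1\bar z_2\,G(\delta z_1+\delta z_2)\,dz.$$
In the binomial expansion of $G$, only the monomials $y^{k+2}\bar y^k$ contribute to $\kappa$, and each of their coefficients contains the factor $p-2$. Hence, for small $\delta$,
$$\kappa=\frac{p(p-2)}4\,\delta^2+O\big(|p-2|\,\delta^4\big).$$
Thus $|\kappa|\ges|p-2|$ for a suitable $\delta\approx1$. By Jensen's inequality, $\N^*(\kappa J(\xi\zeta X);|X|^{p-1})\les E$. We conclude by \eqref{scale} and Proposition~\ref{equiv}.
\end{proof}

Let $E=\E(X)+\E(\xi X)$. Applying the lemma to the vector $\xi X$, with both multipliers equal to $\bar\xi$, we get $\E(\bar\xi X)\le2K_0E$. The lemma also shows that $\max_{|n|\le2^j}\E(\xi^nX)$ grows by a factor at most $3K_0$ when $j$ increases by one. So the growth in $n$ is only polynomial:
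\begin{equation}\label{powers}
\E(\xi^nX)\le(4+4|n|)^mE,\qquad n\in\mathbb Z,\qquad m=\log_2(3K_0)\les\Lambda.
\end{equation}

To keep track of constants we work in a Gevrey class. Call a function on $[0,1]$ \emph{admissible} if it extends to a smooth function $h$ supported in $[-\frac14,\frac54]$ such that $\|h^{(n)}\|_\infty\le C^{n+1}(n!)^2$ for all $n$, with $C\les1$. Derivative bounds of this form are preserved by products and by composition with analytic functions. For a periodic function they imply that the Fourier coefficients are $O(e^{-c\sqrt{|n|}})$.

\begin{prop}\label{smooth}
Let $V=(V_1,V_2)\in L_p(\O;H_1\oplus H_2)$, and let $r=|V_2|^2/|V|^2$, with $r=0$ where $V=0$. For every admissible $h$,
$$\N^*\big(h(r)JV;|V|^{p-1}\big)\le K\E(V)\qquad\text{and}\qquad\N\big(h(r)V;|V|\big)\le K\E(V).$$
\end{prop}

\begin{proof}
The function $r$ is the same for $V$ and $JV$. So, by \eqref{selfdual}, the second inequality is the first one for the adjoint semigroup and the vector $JV$. We prove the first.

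Let $R(x_1,x_2)=(x_1,2x_2)$ and $\gamma=\frac{p-2}2$. By Proposition~\ref{equiv}, $\E(RV)\les\E(V)$. Since $R^{-1}J(RV)=(1+3r)^\gamma JV$, the same proposition gives
$$\N^*\big((1+3r)^\gamma JV;|V|^{p-1}\big)\les\E(V).$$
Put
$$g=\frac{(1+3r)^\gamma-1}{4^\gamma-1}\in[0,1],\qquad X=(1-\i g)JV,\qquad\xi=\frac{1+\i g}{1-\i g}.$$
Since $|4^\gamma-1|\approx|p-2|$, we have $\N^*(gJV;|V|^{p-1})\le K\E(V)$. Both $X$ and $\xi X$ are linear combinations of $JV$ and $gJV$, and their modulus is comparable to $|V|^{p-1}$. Hence $\E^*(X)+\E^*(\xi X)\le K\E(V)$. By \eqref{powers} for the adjoint semigroup,
$$\N^*(\xi^nX;|V|^{p-1})\le K(4+4|n|)^m\,\E(V).$$

The map $r\mapsto\arg\xi=2\arctan g$ is an analytic diffeomorphism from $[-\frac14,\frac54]$ onto a subinterval of $(-\pi,\pi)$, with bounds locally uniform in $p$. Therefore
$$\frac{h(r)}{1-\i g}=\sum_{n\in\mathbb Z}c_n\xi^n\qquad\text{with}\quad|c_n|\les e^{-c\sqrt{|n|}},\quad c\approx1.$$
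So $h(r)JV=\sum_nc_n\xi^nX$, and convexity gives
$$\N^*\big(h(r)JV;|V|^{p-1}\big)\le K\sum_ne^{-c\sqrt{|n|}}(4+4|n|)^m\,\E(V).$$
The logarithm of the last sum is $\les m^2\les\Lambda^2$.
\end{proof}

We now fix the cut-offs. Let $\psi(x)=e^{-1/x}$ for $x>0$ and $\psi(x)=0$ for $x\le0$. Put
$$\vartheta(x)=\frac{\psi(x)}{\psi(x)+\psi(1-x)},\qquad\eta(r)=\vartheta(8r-1),\qquad\chi(r)=\vartheta(4r-2).$$
Thus $\eta$ rises from $0$ to $1$ on $[\frac18,\frac14]$, and $\chi$ does so on $[\frac12,\frac34]$. All positive powers of $\vartheta$ satisfy the Gevrey bounds above. Let $\theta=\max(1,p-1)$ and, for $a,x\ge0$,
$$r(a,x)=\frac{x^{2\theta}}{a^{2\theta}+x^{2\theta}},\qquad r(0,0)=0.$$
The vector $U'$ in the next proposition is our smooth substitute for $\max(|U|,|u|)$.

\begin{prop}\label{cutoff}
Let $U\in L_p(\O;H)$ and $u\in L_p(\O)$. Put $r=r(|U|,|u|)$ and $E=\E(U)+\E(u)$.
\begin{enumerate}[\rm(i)]
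\item There is $U'\in L_p(\O;H\oplus\com)$ such that
$$|U'|^{2\theta}=|U|^{2\theta}+\chi(r)|u|^{2\theta}\qquad\text{and}\qquad\E(U')\le KE.$$
\item The function $W=\eta(r)^{p-1}Ju$ satisfies $\N^*(W;|u|^{p-1})\le KE$.
\end{enumerate}
\end{prop}

\begin{proof}
We join $U$ and $u$ in the space whose exponent is less than $2$, where enlarging the weight decreases $\N$. If $p<2$, let $V=(U,u)$. Then
$$\E(V)\les\N(U;|V|)+\N(u;|V|)\le\N(U;|U|)+\N(u;|u|)\les E.$$
If $p>2$, let $V=J'(JU,Ju)$. The same computation in $L_{p'}$, together with \eqref{selfdual}, again gives $\E(V)\les E$. In both cases
$$|V|^{2\theta}=|U|^{2\theta}+|u|^{2\theta},\qquad r=|V_2|^2/|V|^2,$$
and $V_2$ is a nonnegative multiple of $u$. So, wherever $r>0$,
$$u=r^{\frac1{2\theta}-\frac12}\,V_2,\qquad Ju=r^{\frac{p-1}{2\theta}-\frac12}\,(JV)_2.$$

(i) Take $U'=h(r)V$ with $h(r)=(1-r+r\chi(r))^{1/2\theta}$. As $1-r+r\chi(r)\ge\frac14$, the function $h$ is admissible and $|U'|\approx|V|$. Propositions~\ref{equiv} and~\ref{smooth} give $\E(U')\le KE$.

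(ii) Since $\eta$ vanishes near $0$, we can write $\eta(r)u=h_1(r)V_2$ and $W=h_2(r)(JV)_2$ with admissible $h_1,h_2$. If $p<2$, then $p'>2$, so
$$\N^*(W;|u|^{p-1})\le\N^*(W;|V|^{p-1})\le KE.$$
If $p>2$, let $y=\eta(r)u$. Then $W=Jy$ and $|y|\le|u|\le|V|$, whence
$$\N^*(W;|u|^{p-1})\le\N^*(Jy;|y|^{p-1})\approx\N(y;|y|)\le\N(y;|V|)\le KE.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We divide the proof into five steps. From now on $K$ is the fixed constant of Proposition~\ref{cutoff}. Recall that $u_t=P_tf$ and $w=\sup_t|M_tf|$.

\step{Step 1: The choice of times.}
For each $i\in\mathbb Z$ choose $s_i\in[2^{-i},2^{-i+1}]$ at which $\E(u_t)$ does not exceed its mean over this interval. Put $y_i=u_{s_i}$. By \eqref{total},
\begin{equation}\label{grid}
\sum_is_i\,\E(y_i)\le2\|f\|_p^p.
\end{equation}
By Lemma~\ref{increment} and telescoping, every increasing sequence $(i_k)$ of integers satisfies
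\begin{equation}\label{telescope}
\sum_k\int_\O\f_p\big(|y_{i_{k-1}}|,|y_{i_k}-y_{i_{k-1}}|\big)\,d\mu\les\|f\|_p^p.
\end{equation}
Let $L=2^N$ be the least power of $2$ such that $2^L\ge4K^2$. Then
\begin{equation}\label{Nbound}
N+1\les\log(1+\Lambda).
\end{equation}
The next two steps prove
\begin{equation}\label{sparse}
\big\|\sup_{k\in\mathbb Z}|y_{kL}|\,\big\|_p\les\|f\|_p.
\end{equation}
Fix $k_0\in\mathbb Z$ and $n\ge1$. For $0\le k\le n$ put $t_k=s_{(k_0+k)L}$ and $x_k=u_{t_k}$, and for $k\ge1$ put $d_k=x_k-x_{k-1}$. Then $t_k\le t_{k-1}/(2K^2)$. By monotone convergence, it suffices to bound $\max_{k\le n}|x_k|$ uniformly in $k_0$ and $n$.

\step{Step 2: A running maximum of controlled energy.}
Let $U_0=x_0$, and let $U_k$ be the vector given by Proposition~\ref{cutoff}\,(i) for the pair $(U_{k-1},x_k)$. Put $a_k=|U_k|$. The formula for $|U'|$ shows that $a_k\ge a_{k-1}$ and $|x_k|\le2a_k$. Moreover,
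\begin{equation}\label{update}
a_k\ne a_{k-1}\quad\Longrightarrow\quad r(a_{k-1},|x_k|)\ge\tfrac12\ \text{ and }\ r(a_k,|x_k|)\ge\tfrac13.
\end{equation}
Each step may multiply the energy by $K$, but the gap between the times compensates:
$$t_k\E(U_k)\le\tfrac12\,t_{k-1}\E(U_{k-1})+K\,t_k\E(x_k).$$
Thus $\sum_kt_k\E(U_k)\les K\|f\|_p^p$ by \eqref{grid}. Define
$$F(a,x)=\eta\big(r(a,|x|)\big)^{p-1}Jx,\qquad W_k=F(a_k,x_k).$$
Proposition~\ref{cutoff}\,(ii) gives $\sum_kt_k\,\N^*(W_k;|x_k|^{p-1})\les K^2\|f\|_p^p$. Replacing $t_k$ by the next time removes the factor $K^2$:
\begin{equation}\label{slow}
\sum_{k=0}^{n-1}t_{k+1}\,\N^*(W_k;|x_k|^{p-1})\les\|f\|_p^p.
\end{equation}

\step{Step 3: Doob's argument.}
For $a\ge0$ and $x\in\com$ let
$$\Phi(a,x)=\int_0^{|x|}y^{p-1}\,\eta\big(r(a,y)\big)^{p-1}dy.$$
Then $0\le\Phi(a,x)\le|x|^p$. If $r(a,|x|)\ge\frac14$, then $\Phi(a,x)=\frac1p|x|^p-c_0a^p$, where
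$$c_0=\int_0^\infty y^{p-1}\big(1-\eta(r(1,y))^{p-1}\big)\,dy\approx1.$$
So \eqref{update} implies, for $k\ge1$,
\begin{equation}\label{drop}
\Phi(a_{k-1},x_k)-\Phi(a_k,x_k)=c_0(a_k^p-a_{k-1}^p),\qquad W_k=F(a_{k-1},x_k).
\end{equation}
The gradient of $\Phi(a,\cdot)$ is $F(a,\cdot)$, and $\|D_xF(a,x)\|\les|x|^{p-2}$. By \eqref{segment},
\begin{align}
&\big|\Phi(a_{k-1},x_k)-\Phi(a_{k-1},x_{k-1})-\Re\big(d_k\overline{W_{k-1}}\big)\big|\les\f_p(|x_{k-1}|,|d_k|),\label{second}\\
&|W_k-W_{k-1}|\les(|x_k|+|d_k|)^{p-2}|d_k|.\label{lip}
\end{align}
We sum the first identity in \eqref{drop} over $k$, integrate, and apply \eqref{second} and \eqref{telescope}. Since $|\la d_1,W_0\ra|\le2\|f\|_p^p$, this yields
\begin{equation}\label{doob}
\|a_n\|_p^p\les\|f\|_p^p+\sum_{k=2}^n|\la d_k,W_{k-1}-W_{k-2}\ra|+\sum_{k=2}^n|\la d_k,W_{k-2}\ra|.
\end{equation}

Consider the first sum. Since $\f_p(a,x)/x$ is increasing in $x$, \eqref{lip} gives
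\begin{align*}
|d_k|\,|W_{k-1}-W_{k-2}|&\les\f_p(|x_{k-1}|,|d_k|)+\f_p(|x_{k-1}|,|d_{k-1}|)\\
&\approx\f_p(|x_{k-1}|,|d_k|)+\f_p(|x_{k-2}|,|d_{k-1}|).
\end{align*}
So this sum is $\les\|f\|_p^p$ by \eqref{telescope}.

For a martingale, the terms of the second sum would vanish. Here we have $d_k=(I-P_\tau)x_k$ with $\tau=t_{k-1}-t_k\le t_{k-1}$, so
$$\la d_k,W_{k-2}\ra=\la x_k-x_{k-2},(I-P_\tau^*)W_{k-2}\ra+\la(I-P_\tau)x_{k-2},W_{k-2}\ra.$$
We estimate both terms with the weight $a=|x_{k-2}|$. For the first we use \eqref{young} and \eqref{jensen}. For the second we use $\pi_\tau\le\tau\nu$, Lemma~\ref{bilinear} and Proposition~\ref{equiv}. The result is
\begin{align*}
|\la d_k,W_{k-2}\ra|\les{}&\int_\O\f_p\big(|x_{k-2}|,|x_k-x_{k-2}|\big)\,d\mu\\
&+t_{k-1}\,\E(x_{k-2})+t_{k-1}\,\N^*(W_{k-2};|x_{k-2}|^{p-1}).
\end{align*}
Each of these three terms has sum $\les\|f\|_p^p$. This follows respectively from \eqref{telescope} (for even and odd $k$ separately), from \eqref{grid} and from \eqref{slow}. Hence $\|a_n\|_p\les\|f\|_p$ by \eqref{doob}, and \eqref{sparse} is proved.

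\step{Step 4: Filling the gaps.}
Put $v=w$ if $p<2$, and $v=0$ if $p>2$. By \eqref{sub}, in both cases
\begin{equation}\label{weight}
\f_p(v,x)\les\f_p(|u_t|,x),\qquad t>0,\ x\ge0.
\end{equation}
For $y\ge0$ let $\Theta(y)=y^{1/p}+v^{1-p/2}y^{1/2}$, the second term being omitted when $p>2$. Fix a point of $\O$, and let $G,X\ge0$ be functions on an auxiliary measure space with measure $\sigma$. Splitting according to whether $X\le v$ or $X>v$ and using H\"older's inequality, we get
\begin{equation}\label{holder}
\int GX\,d\sigma\les\big(\|G\|_{L_2(\sigma)}+\|G\|_{L_{p'}(\sigma)}\big)\,\Theta\Big(\int\f_p(v,X)\,d\sigma\Big).
\end{equation}
In particular $x\les\Theta(\f_p(v,x))$ for $x\ge0$. Let $\alpha=\min(1,\frac p2)$. H\"older's inequality on $\O$ and $\|f\|_p\le\|w\|_p$ show that, for a function $\Xi\ge0$,
\begin{equation}\label{theta}
\|\Xi\|_1\les\|f\|_p^p\quad\Longrightarrow\quad\|\Theta(\Xi)\|_p\les\|f\|_p^\alpha\,\|w\|_p^{1-\alpha}.
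\end{equation}

For $0\le l<N$ let $D_l=\sup_j|y_{(j+1)2^l}-y_{j2^l}|$. By \eqref{telescope} and \eqref{weight}, $\|\f_p(v,D_l)\|_1\les\|f\|_p^p$. Thus $\|D_l\|_p\les\|f\|_p^\alpha\|w\|_p^{1-\alpha}$. Expanding indices in base $2$, as in the Rademacher-Menshov theorem, we have
$$\sup_i|y_i|\le\sup_k|y_{kL}|+\sum_{l<N}D_l.$$
Together with \eqref{sparse}, this gives
\begin{equation}\label{dyadic}
\big\|\sup_i|y_i|\,\big\|_p\les(N+1)\,\|f\|_p^\alpha\,\|w\|_p^{1-\alpha}.
\end{equation}

\step{Step 5: Return to the ergodic averages.}
Define the following functions on $\O$:
$$\Xi_\rho=\int_0^\infty\f_p\big(v,|u_\rho-T_su_\rho|\big)\,d\nu(s),\qquad\Xi=\int_0^\infty\Xi_\rho\,d\rho+\sum_is_i\,\Xi_{s_i}.$$
By \eqref{weight}, Proposition~\ref{equiv}, \eqref{total} and \eqref{grid}, we have $\|\Xi\|_1\les\|f\|_p^p$. Given $\tau>0$, choose $i$ such that $s_i\le\tau^\beta\le4s_i$, and write
$$M_\tau f-y_i=(M_\tau-I)y_i+\int_0^{s_i}M_\tau Bu_\rho\,d\rho.$$
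For the first term, Jensen's inequality gives
$$\f_p\big(v,|(M_\tau-I)y_i|\big)\le\frac1\tau\int_0^\tau\f_p\big(v,|T_sy_i-y_i|\big)\,ds\les\tau^\beta\,\Xi_{s_i}\les\Xi.$$

For the second term, consider
$$h_\tau(s)=\frac{s^{-\beta}-(s-\tau)^{-\beta}\mathbf 1_{\{s>\tau\}}}{\Gamma(1-\beta)\,\tau},\qquad s>0.$$
This function is integrable, has integral zero, and has Laplace transform $z^\beta\,\frac{1-e^{-\tau z}}{\tau z}$. Hence
$$M_\tau B=\int_0^\infty h_\tau(s)(T_s-I)\,ds.$$
By homogeneity, $|h_\tau(s)|\,ds=G(s/\tau)\,d\nu(s)$ for a function $G$ independent of $\tau$. It satisfies
$$G(s)\les s\ \text{ on }(0,1),\qquad G(s)\les(s-1)^{-\beta}\ \text{ on }(1,2),\qquad G(s)\les1\ \text{ on }(2,\infty).$$
By the choice of $\beta$, we have $\int G^qd\nu\les1$ for $q\in\{2,p'\}$. So for these $q$,
$$\int_0^{s_i}\!\!\int_0^\infty G(s/\tau)^q\,d\nu(s)\,d\rho=s_i\tau^{-\beta}\int_0^\infty G^q\,d\nu\les1.$$
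Now \eqref{holder}, with $d\sigma=d\nu(s)\,d\rho$ and $X=|u_\rho-T_su_\rho|$, shows that the second term is $\les\Theta(\Xi)$.

We have thus proved the pointwise bound $w\les\sup_i|y_i|+\Theta(\Xi)$. By \eqref{theta} and \eqref{dyadic},
$$\|w\|_p\les(N+1)\,\|f\|_p^\alpha\,\|w\|_p^{1-\alpha}.$$
As $\|w\|_p$ is finite, $\|w\|_p\les(N+1)^{1/\alpha}\|f\|_p$. Finally, $0\le\frac1\alpha-1\le\min(1,|p-2|)$, so \eqref{Nbound} implies $(N+1)^{1/\alpha}\les\log(1+\Lambda)$. The theorem is proved. \qed

\section{Proofs of Theorem~\ref{discrete}, Corollary~\ref{pointwise} and Corollary~\ref{stein}}\label{consequences}

\begin{proof}[Proof of Theorem~\ref{discrete}]
We use the suspension of $T$. On $L_p([0,1);L_p(\O))=L_p([0,1)\times\O)$, the formula
$$(S_tF)(s)=T^{\lfloor s+t\rfloor}F\big(s+t-\lfloor s+t\rfloor\big)$$
defines a strongly continuous contraction semigroup. For the constant function $F(s)=f$,
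$$\frac1n\int_0^n(S_tF)(s)\,dt=M_n^Tf+\frac sn\,(T^nf-f).$$
Moreover,
\begin{equation}\label{tail}
\sum_{n\ge1}\frac{\|T^nf-f\|_p^p}{n^p}\les\|f\|_p^p.
\end{equation}
So the assertion follows from Theorem~\ref{main} applied to $\{S_t\}_{t>0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pointwise}]
By the maximal inequalities and Banach's principle, it suffices to treat a dense set of functions in each case.

By the mean ergodic theorem, $\ker(I-T)+\operatorname{im}(I-T)$ is dense. If $f=g-Tg$, then $M_n^Tf=(g-T^ng)/n$, which tends to $0$ almost everywhere by \eqref{tail}.

Similarly, $\ker A+\operatorname{im}A$ is dense. If $f=Ag$ and $n\le t\le n+1$, then
$$|M_tf|\le\frac1n\Big(|g|+|T_ng|+\int_n^{n+1}|T_sf|\,ds\Big).$$
The $p$-th powers of the norms of the right hand sides are summable in $n$, so $M_tf\to0$ almost everywhere as $t\to\infty$.

Finally, for $f$ in the domain of $A$ we have $|M_tf-f|\le\int_0^t|T_sAf|\,ds$. This tends to $0$ almost everywhere as $t\to0$.
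\end{proof}

\begin{proof}[Proof of Corollary~\ref{stein}]
Fix $\gamma<\gamma'<\gamma_0$. Let $w_\pm$ be the maximal functions of the ergodic averages of $f$ for the two contraction semigroups $\{T_{te^{\pm\i\gamma'}}\}_{t>0}$. They are controlled by Theorem~\ref{main}.

The $L_p$-valued function $F(z)=\int_0^1T_{sz}f\,ds$ is bounded and analytic on $\Sigma_{\gamma_0}$. On $\Sigma_{\gamma'}$ it is therefore the Poisson integral of its values on the two boundary rays, and so $|F(z)|\le w_++w_-$ there. We have $T_zf=(zF(z))'$. Cauchy's formula on the circle with center $z$ and radius $\frac12|z|\sin(\gamma'-\gamma)$ then gives $|T_zf|\le C_{\gamma,\gamma'}(w_++w_-)$ for $z\in\Sigma_\gamma$.
\end{proof}

\section{The case $p=2$ revisited and optimality}\label{optimality}

\begin{proof}[Proof of Theorem~\ref{optimal}]
The upper estimates are Theorems~\ref{main} and~\ref{discrete}. Approximating $M_t$ by Riemann sums shows that $1\le\mathsf C_p\le\mathsf C^{\mathrm d}_p$. It remains to bound $\mathsf C_p$ from below for $p$ close to $2$.

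Let $d$ be the largest integer such that $|p-2|\le4^{-d}$; we may assume that $d$ is large. For $1\le j,k\le d$ put
$$e_k(j)=\frac1d\sum_{l=0}^{d-1}e^{2\pi\i l(j-k+\frac12)/d}=\frac1d\Big(1+\i\cot\frac{\pi(j-k+\frac12)}d\Big).$$
The matrix $(e_k(j))$ is a unitary circulant matrix that fixes the constant vectors. Thus $(e_k)$ is an orthonormal basis of $\ell_2^d$, we have $|e_k(j)|\le1$, and $f=\sum_ke_k$ is the constant function $1$. Define $A$ by $Ae_k=2^ke_k$.

We first check that $e^{-tA}$ is contractive on $\ell_p^d$. For $0\le y\le1$, the mean value theorem in the exponent gives $|y^{p-1}-y|\le|p-2|$. So if $\|x\|_2=1$, then $\|Jx-x\|_2\le\sqrt d\,|p-2|$, and
$$\Re\la Ax,Jx\ra\ge\la Ax,x\ra-2^d\sqrt d\,|p-2|\ge2-1>0.$$
By homogeneity this positivity holds for all $x\neq0$, and the Lumer-Phillips theorem applies.

Next, $M_tf=\sum_km(2^kt)\,e_k$ with $m(z)=(1-e^{-z})/z$. Since
$$\big|m(2^{k-j})-\mathbf 1_{\{k\le j\}}\big|\le2^{-|k-j|},$$
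we obtain, for $\frac d4\le j\le\frac d2$,
$$|M_{2^{-j}}f(j)|\ge\Big|\sum_{k\le j}e_k(j)\Big|-3\ge\frac1d\sum_{l=0}^{j-1}\cot\frac{\pi(l+\frac12)}d-3\ges\log d.$$
These $j$ make up a fixed proportion of $\{1,\dots,d\}$, and $|f|=1$. Hence
$$\mathsf C_p\ges\log d\approx\log\log\frac1{|p-2|}.\qedhere$$
\end{proof}

\noindent{\bf Historical comments.}
(i) For $p=2$ every $d$ is allowed in the construction above, and we recover the failure of the maximal inequality on $L_2$. The basis $(e_k)$ is a version of Menshov's divergent orthogonal system. The use of divergent orthogonal series in ergodic theory goes back to Burkholder \cite{Bu}.

(ii) Uniform convexity gives \emph{norm} estimates for the oscillation of the ergodic averages of any contraction; see Avigad and Rute \cite{AR}. Lemma~\ref{increment} is an estimate of that kind. Such estimates also hold on $L_2$, so they cannot by themselves give pointwise convergence.

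(iii) The extraction of a Taylor coefficient in Lemma~\ref{product} is modelled on the proof of the Plotkin-Rudin equimeasurability theorem \cite{Ru}. The passage from polynomial growth of powers to a smooth calculus is a classical device; see Dixmier \cite{Di}.

(iv) The monotonicity of integral functionals along a semigroup is the principle behind the heat flow method of Carbonaro and Dragi\v cevi\'c \cite{CD}. They work with symmetric semigroups that are contractive on every $L_q$. In our setting the only monotone functional given in advance is the $p$-th power of the norm, and section~\ref{calculus} supplies the control of the others.

\end{document}
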